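\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
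\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Sharp H\"older regularity of the IDS]{Sharp H\"older regularity of the integrated density of states for quasi-periodic operators with analytic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integrated density of states of a quasi-periodic long-range operator on $\ell^2(\Z^d)$, with Diophantine frequency and large analytic potential, is $\frac1{2m_0}$-H\"older continuous, where $2m_0$ bounds the cardinality of the level sets of the potential. There is no loss in the exponent, and the hopping need only decay polynomially. For one-frequency Schr\"odinger operators we obtain the exponent $\frac1{2\omega(E)}$, where $\omega$ is the acceleration, in the whole regime of positive Lyapunov exponent. This proves a conjecture of You, including the endpoint. We also show that, for a generic analytic potential, this exponent is optimal at every energy of that regime.
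\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the quasi-periodic long-range operators
\begin{equation}\label{long}
(L^{\lambda W}_{V,\alpha,\theta}u)_n=\sum_{k\in\Z^d}\widehat V_ku_{n-k}+\lambda W(\theta+\langle n,\alpha\rangle)u_n,\qquad n\in\Z^d.
\end{equation}
Here $W$ is real analytic on $\T=\R/\Z$, and the $\widehat V_k$ are the Fourier coefficients of a real function $V$ on $\T^d$. The frequency is always Diophantine, $\alpha\in{\rm DC}_d(\kappa,\tau)$, that is, $\|\langle n,\alpha\rangle\|_{\R/\Z}\ge\kappa|n|^{-\tau}$ for $n\ne0$. We take $\tau$ to be an integer. Three related models should be kept in mind.\\
{\bf Example 1.} For $V(x)=\sum_i2\cos2\pi x_i$, \eqref{long} is a Schr\"odinger operator on $\Z^d$.\\
{\bf Example 2.} If moreover $d=\lambda=1$, we get the one-frequency Schr\"odinger operator
\begin{equation}\label{schr}
(H_{W,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+W(\theta+n\alpha)u_n.
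\end{equation}
{\bf Example 3.} The Aubry dual of \eqref{long} acts on $\ell^2(\Z)$, with hopping $\widehat W_k$ and potential $\lambda^{-1}V(x+n\alpha)$.

The integrated density of states (IDS) is $\cN(E)=\int_\T\mu_\theta(-\infty,E]\,d\theta$, with $\mu_\theta$ the spectral measure of $\delta_0$. The IDS of Example 3 is $\cN(\lambda\,\cdot)$. Our aim is to find the H\"older exponent of $\cN$.

\subsection{Regularity of the IDS at large coupling}
For the almost Mathieu operator at large coupling, Bourgain \cite{B} obtained every exponent below $\frac12$. For the cosine potential, the exponent $\frac12$ follows by duality from the work of Hadj Amor \cite{HA}; see also Avila--Jitomirskaya \cite{AJ}. Ge, You and Zhao \cite{GYZ} treated \eqref{long} with $V$ analytic and $W$ a trigonometric polynomial whose level sets have at most $2m_0$ points. They obtained the exponent $\frac1{2m_0}-\e$ for $\lambda\ge\lambda_0(\e)$, and remarked that it should be possible to remove $\e$. Their result was extended to analytic $W$ by Cao--Shi--Zhang \cite{CSZ}, with $\lambda_0$ independent of $\e$, and by Li--Wang--You--Zhou \cite{LWYZ}. Both extensions keep the loss $\e$. Our first result removes it.

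\begin{Theorem}\label{main}
Let $\alpha\in{\rm DC}_d(\kappa,\tau)$. Let $W$ be real analytic, and suppose that for each $E\in\R$ the function $W-E$ has at most $2m_0$ zeros on $\T$, counted with multiplicity. There is $s=s(d,\tau,m_0)$ with the following property. If $\sum_k|\widehat V_k|(1+|k|)^s<\infty$, there are $\lambda_0$ and $C$, depending on $\alpha,W,V$, such that for $\lambda\ge\lambda_0$ the IDS of \eqref{long} satisfies
$$
|\cN(E)-\cN(E')|\le C\Big|\frac{E-E'}{\lambda}\Big|^{\frac1{2m_0}},\qquad E,E'\in\R.
$$
\end{Theorem}
\begin{Remark}
Every non-constant analytic $W$ satisfies the hypothesis for some $m_0$, and $V$ need only be finitely differentiable. The proof is local in the energy: for $E/\lambda$ and $E'/\lambda$ near $E_0$, only the zeros of $W-E_0$ count. The constants are locally uniform in $W$.
\end{Remark}

\subsection{Regularity of the IDS in the positive Lyapunov exponent regime}
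For \eqref{schr}, let $L(E)$ be the Lyapunov exponent and $\omega(E)$ Avila's acceleration (see Section \ref{global}). When $L>0$, Goldstein and Schlag proved H\"older continuity \cite{GS1}, and then every exponent below $\frac1{2m}$ for potentials close to a trigonometric polynomial of degree $m$ \cite{GS2}. You \cite{Y} conjectured the exponent $\frac1{2\omega(E)}$. Han and Schlag \cite{HS1,HS2} obtained every smaller exponent, and Ge and Jitomirskaya \cite{GJ} reached the endpoint when $\omega(E)=1$. We prove the conjecture for every value of the acceleration.

\begin{Theorem}\label{you}
Let $\alpha$ be Diophantine and $W$ real analytic. Let $E_0$ be in the spectrum of \eqref{schr}, with $L(E_0)>0$. Then, for $E,E'$ in a neighborhood of $E_0$,
$$
|\cN(E)-\cN(E')|+|L(E)-L(E')|\le C|E-E'|^{\frac1{2\omega(E_0)}}.
$$
\end{Theorem}

Whether the H\"older exponent equals $\frac1{2\omega}$ was left open in \cite{HS1}. It does not always: the potential $2\lambda\cos2\pi k\theta$, $\lambda>1$, has acceleration $k$ on the spectrum and a $\frac12$-H\"older IDS \cite{AJ}. Recently Ye and You \cite{YY} constructed, for each $k$, large potentials with a spectral edge at which the exponent is exactly $\frac1{2k}$. Their examples are close to multiples of $(2\cos2\pi\theta-2)^k$, and the singularity comes from the zero of order $2k$ of this function. We show that no degeneracy is needed, and that equality is generic. Let $C_h^\omega$ be the Banach space of real functions on $\T$ with a bounded holomorphic extension to $|\Im z|<h$, with the supremum norm $|\cdot|_h$.

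\begin{Theorem}\label{sharp}
Let $\alpha$ be Diophantine and $h>0$.
\begin{enumerate}
\item Let $W_0\in C_h^\omega$, and let $E$ be in the spectrum of $H_{W_0,\alpha,\theta}$, with positive Lyapunov exponent and acceleration $k$. Arbitrarily close to $W_0$ there is $W\in C^\omega_h$ for which $L(E)>0$, $\omega(E)=k$ and
$$
\liminf_{\eta\to0^+}\frac{\ln\big(\cN(E+\eta)-\cN(E-\eta)\big)}{\ln\eta}=\frac1{2k}.
$$
\item For $W$ in a dense $G_\delta$ subset of $C_h^\omega$, the following holds at every $E$ in the spectrum with $L(E)>0$: the IDS is $\beta$-H\"older in some neighborhood of $E$ if and only if $\beta\le\frac1{2\omega(E)}$.
\end{enumerate}
\end{Theorem}

Taking $W_0=2\lambda\cos2\pi m_0\theta$, we see that Theorem \ref{main} is optimal even among Morse potentials.
\begin{Corollary}
Let $\alpha$ be Diophantine, $m_0\ge1$ and $\lambda>1$. There are analytic Morse functions $W$, arbitrarily close to $2\cos2\pi m_0\theta$ and satisfying the hypothesis of Theorem \ref{main}, such that the IDS of $H_{\lambda W,\alpha,\theta}$ is not $\beta$-H\"older for any $\beta>\frac1{2m_0}$.
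\end{Corollary}
\begin{Remark}
Some arithmetic condition is necessary for H\"older continuity \cite{ALSZ}. We do not look for the weakest one, nor for the smallest $s$.
\end{Remark}

\subsection{Outline of the proofs}
Write $p$ for $2m_0$ or $2\omega(E_0)$. The upper bounds follow from one estimate: at phases with imaginary part about $y$, the resolvent is $O(y^{-p})$. We prove it by induction on scales. Each cluster of resonances is isolated by an absorbing potential, and a winding number shows that the resulting local resolvents have at most $p$ poles in total. The maximum principle then carries a bound $K\dist^{-p}$ to the next scale. We apply it on circles from whose center every pole, old or new, is either very near or very far compared with the radius. As a result $K$ changes only by factors with a convergent product, and no $\e$ appears.

For Theorem \ref{sharp}, we perturb the potential so that all $p$ poles lie on one orbit of the rotation, at rapidly increasing distances. We then use the tunneling between them to fuse them into one pole of order $p$.

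Several ideas come from earlier work. Following the zeros of local determinants in the phase goes back to \cite{B,GS2}, and was combined with a pigeonhole choice of scales in \cite{CSZ}. That the acceleration counts zeros is due to \cite{HS1,GJYZ}. A degeneracy of order $p$, in the form of a Jordan block of the dual cocycle, is the mechanism of \cite{YY}.

\section{Preliminaries}
We write $x\alpha$ for $\langle x,\alpha\rangle$, $B_N=\{x\in\Z^d:\max_i|x_i|\le N\}$ and $\T_y=\{z\in\C/\Z:|\Im z|\le y\}$. Norms without a subscript are $\ell^2$ norms. For real $E$ and $W\in C_h^\omega$ put
$$
\cH(z)_{mn}=\widehat V_{m-n}+(W(z+n\alpha)-E)\delta_{mn},\qquad \epsilon_N=2^{-N}+\sum_{k\notin B_N}|\widehat V_k|.
$$
Thus $\cH(z)^*=\cH(\bar z)$, and translation by $x$ conjugates $\cH(z)$ to $\cH(z+x\alpha)$. We fix an integer $p\ge1$ and assume $|W|_h+|E|+\sum|\widehat V_k|(1+|k|)^s\le C_*$. In Sections 2 and 3, the constants $c,C$ and the meaning of ``$N$ large'' depend only on $d,\kappa,\tau,p,s,h,C_*$.

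\subsection{Winding numbers and the IDS}
On continuous operator families with $f(\theta)_{m+x,n+x}=f(\theta+x\alpha)_{mn}$, the functional $\Tr f=\int_\T f(\theta)_{00}\,d\theta$ is a trace. Consider the logarithm of the Fuglede--Kadison determinant,
$$
u(\zeta,y)=\lim_{t\downarrow0}\tfrac12\Tr\ln(f^*f+t),\qquad f=\cH(\cdot+iy)-\zeta .
$$
Then $u(\zeta,0)=\int\ln|E'-E-\zeta|\,d\cN(E')$. If $f$ depends holomorphically on a parameter, then
$$
\partial\bar\partial\Tr\ln(f^*f+t)=t\Tr\big((f^*f+t)^{-1}(f')^*(ff^*+t)^{-1}f'\big)\ge0
$$
(compare \cite{Br}). Hence $u(\zeta,\cdot)$ is convex on $(-h,h)$. Where $f$ is invertible we have $du=\Re\Tr(f^{-1}df)$, and so $u$ is harmonic in $\zeta$ there.

Call a height $y>0$ \emph{invertible} if $\cH(z)$ is invertible on $\partial\T_y$. For such $y$ set
$$
\nu(y)=\Re\frac1{2\pi i}\int_{\partial\T_y}W'(z)\cH(z)^{-1}_{00}\,dz=\frac{\partial_yu(0,y)-\partial_yu(0,-y)}{2\pi}.
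$$
On the open set of invertible heights, $\nu$ is locally constant by Cauchy's theorem and nondecreasing by convexity. Our standing hypothesis is:
\begin{equation}\tag{H}\label{H}
\text{for some }y_0\in[C_*^{-1},h/2],\qquad \|\cH(z)^{-1}\|\le C_*\text{ on }\partial\T_{y_0}\quad\text{and}\quad\nu(y_0)\le p+\tfrac12 .
\end{equation}

\begin{Lemma}\label{ids}
Assume \eqref{H}, $0<y\le y_0$ and $4\eta C_*\le1$. If $\|\cH(z)^{-1}\|\le\frac1{4\eta}$ on $\partial\T_y$, then $\cN(E+\eta)-\cN(E-\eta)\le Cy$.
\end{Lemma}
\begin{proof}
For $|\zeta|\le2\eta$, the convex function $u(\zeta,\cdot)$ is at most $C$ on $(-h,h)$ and at least $-C$ at $y_0$. It is therefore $C$-Lipschitz on $[0,y_0]$. So $u(\cdot,0)$ is within $Cy$ of $u(\cdot,y)$, which is harmonic on $|\zeta|\le2\eta$. By Jensen's formula,
$$
\int\ln^+\frac{2\eta}{|E'-E|}\,d\cN(E')=\int_0^1u(2\eta e^{2\pi it},0)\,dt-u(0,0)\le2Cy .
$$
The integrand on the left is at least $\ln2$ on $[E-\eta,E+\eta]$.
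\end{proof}

\subsection{Regular points}
\begin{Definition}
Let $M\ge1$. A point $z\in\T_{h/2}$ is \emph{$(N,M,\epsilon)$-regular} if there is a row vector $g$, supported in $B_N$, with
$$
\|g\|_1\le M,\qquad\|g\cH(z)-\delta_0\|_1\le\epsilon,
$$
and the same is true at $\bar z$. We call $\|g\cH(z)-\delta_0\|_1$ the \emph{error} of $g$. A site $x$ is regular at $z$ if $z+x\alpha$ is regular; we then translate $g$ to $x$, so that $g\cH(z)$ is close to $\delta_x$.
\end{Definition}

\begin{Lemma}\label{line}
If every point of $\partial\T_y$ is $(N,M,\frac12)$-regular, then $\|\cH(z)^{-1}\|\le2M$ on $\partial\T_y$.
\end{Lemma}
\begin{proof}
The rows at all sites and a Neumann series give a left inverse with absolute row sums at most $2M$. The rows at $\bar z$ give a right inverse with absolute column sums at most $2M$. The two coincide, and the Schur test applies.
\end{proof}

\begin{Lemma}\label{neumann}
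Let $N\ge8$, $\epsilon\le\frac14$ and $M\epsilon_N\le\frac1N$. Suppose all sites of $B_{2N^2}$ are $(N,M,\epsilon)$-regular at $z_0$. Then there is a row $g(z)$, supported in $B_{3N^2}$ and holomorphic for $|z-z_0|\le c/M$, with
$$
\|g(z)\|_1\le2M,\qquad\|g(z)\cH(z)-\delta_0\|_1\le2M\epsilon_N,\qquad\|g(z_0)\|_1\le\frac M{1-\epsilon-1/N}.
$$
\end{Lemma}
\begin{proof}
Let $G$ be the matrix with the given rows at the sites of $B_{2N^2}$ and zero rows elsewhere. Let $\cH^N$ be $\cH$ with the hopping truncated to $B_N$. Then $U=1-G\cH^N(z)$ has range $2N$, and its rows in $B_{2N^2}$ have $\ell^1$ norm at most $\epsilon+\frac1N+CM|z-z_0|\le\frac12$. Take $g=\delta_0\sum_{j<N}U^jG$, so that $g\cH^N=\delta_0-\delta_0U^N$.
\end{proof}

\subsection{Global theory of one-frequency Schr\"odinger operators}\label{global}
For \eqref{schr} let
$$
S(z)=\begin{pmatrix}E-W(z)&-1\\1&0\end{pmatrix},\qquad S_n(z)=S(z+(n-1)\alpha)\cdots S(z).
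$$
Put $L_n(E,y)=\frac1n\int_\T\ln\|S_n(\theta+iy)\|\,d\theta$ and $L(E,y)=\inf_nL_n(E,y)$. We omit $y$ when it is $0$. The acceleration is $\omega(E)=\frac1{2\pi}\partial_yL(E,0^+)$. We use the following known results.
\begin{enumerate}
\item[(F1)] $L(E)$ is continuous in $(W,E)\in C_h^\omega\times\R$ \cite{BJ,JKS}.
\item[(F2)] There is $\sigma\in(0,1)$ such that, for large $n$, $|\frac1n\ln\|S_n(\theta)\|-L_n(E)|\le n^{-\sigma}$ outside a set of $\theta\in\T$ of measure at most $e^{-n^\sigma}$. This is uniform on bounded sets of $(W,E)$ \cite{BG}.
\item[(F3)] $L(E,\cdot)$ is even, convex and piecewise affine, with slopes in $2\pi\Z$. If $L(E,y)>0$, then the cocycle $(\alpha,S(\cdot+iy))$ is uniformly hyperbolic if and only if $L(E,\cdot)$ is affine near $y$ \cite{A}.
\end{enumerate}
Suppose $L(E)>0$. By (F3), $\omega(E)\ge1$ if $E$ is in the spectrum. If $L(E,\cdot)$ is affine near $y>0$, the stable and unstable solutions give a bounded Green's function, so $y$ is invertible. Let $\Pi$ be the projection onto the unstable direction along the stable one. The usual variation formula reads $\partial_yL=\Re\int\tr(\Pi S^{-1}\partial_yS)\,d\theta$. The only nonzero entry of $S^{-1}\partial_yS$ is $iW'$, in position $(2,1)$, and $\Pi_{12}=\cH^{-1}_{00}$. Hence
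\begin{equation}\label{acc}
\nu(y)=\tfrac1\pi\partial_yL(E,y).
\end{equation}
Since $\nu$ is locally constant, \eqref{acc} holds at every invertible height.

\section{A quantitative resolvent estimate at complex phases}
Let $b=b(d,\tau)$ be the integer of Lemma \ref{cells} below. We say that $\cP(N,K,a)$ holds if $1\le K\le N$ and there is a set $Z$ of at most $2p$ points such that, for all $\rho\in[N^{-a},N^{-b}]$,
$$
z\in\T_{N^{-b}},\quad\dist(z,Z+B_N\alpha)\ge\rho\quad\Longrightarrow\quad z\text{ is }(N,K\rho^{-p},\tfrac1N)\text{-regular}.
$$

\begin{Theorem}\label{res}
There are $a_0$ and $s$, depending only on $d,\tau,p$, with the following property. Assume \eqref{H}, and assume $\cP(N,K,a_0)$ for one sufficiently large $N$. Then for each $0<y\le N^{-b}$ there is $y'\in[y/2,y]$ such that
$$
\|\cH(z)^{-1}\|\le CKy^{-p},\qquad z\in\partial\T_{y'}.
$$
\end{Theorem}
The proof takes four steps. Throughout, $N$ is large and \eqref{H} holds.

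\medskip\noindent{\bf Step 1: Absorbing potentials.}
\begin{Lemma}\label{absorb}
Let $Y\subset\Z^d$ be finite and nonempty, $M_1\le M$ and $\#Y\,M_1^2|\Im z|\le\frac1N$. Suppose that, at $z$, each $x\in Y$ is either $(N,M_1,\frac12)$-regular, or $(N,M,\frac12)$-regular with $x+B_N\subset Y$. Then $A=\cH(z)-i1_{Y^c}$ is invertible and $\|A^{-1}\|\le C\,\#Y\,M^2$.
\end{Lemma}
\begin{proof}
Let $Au=f$ and $m=\|1_{Y^c}u\|$. The imaginary part of $\langle u,Au\rangle$ gives
$$m^2\le\|f\|\|u\|+C|\Im z|\|u\|^2.$$
Applying the row at $x\in Y$ to $\cH u=f+i1_{Y^c}u$ gives $|u(x)|\le M\|f\|+M_1m+\frac12(\max_Y|u|+m)$. Therefore
$$
\|u\|^2\le C\,\#Y(M^2\|f\|^2+M_1^2m^2)\le C\,\#Y\,M^2(\|f\|^2+\|f\|\|u\|)+\tfrac CN\|u\|^2 .
$$
This is the required bound. Finally, $A$ is a finite rank perturbation of the invertible operator $\cH(z)-i$, so it has index zero.
\end{proof}

\noindent{\bf Step 2: Counting the local poles.}
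Fix $M_1\le M$ and $0<y\le\frac1N$. Consider finitely many closed intervals $I_c\subset\T$, with boxes $X_c=B_{n_c}$ and $Y_c=B_{n_c'}$, where $n_c'\ge n_c+6N^2$. Put $Q_c=\{z\in\T_y:\Re z\in I_c\}$. The rectangles $Q_c+x\alpha$, $x\in X_c$, are called \emph{cells}. Let $\Omega$ be $\T_y$ minus the interiors of the cells. We speak of a \emph{system of cells} if:
\begin{enumerate}
\item[(C1)] the intervals $I_c+x\alpha$, $x\in Y_c$, are disjoint for distinct pairs $(c,x)$;
\item[(C2)] at each $z\in\Omega$, all sites of $B_{2N^2}$ are $(N,M,\frac14)$-regular;
\item[(C3)] at each $z\in Q_c$, all sites of $Y_c\setminus X_c$ are $(N,M_1,\frac12)$-regular;
\item[(C4)] $\#Y_c\,M_1^2y\le\frac1N$, and $\Lambda^{10}\epsilon_N\le1$ for some $\Lambda\ge N+M+\sum_c\#Y_c$.
\end{enumerate}
Then $y$ is invertible by Lemma \ref{line}. Define
$$
A_c(z)=\cH(z)-i1_{\Z^d\setminus Y_c},\qquad\widetilde A_c(z)=A_c(z)-i1_{X_c}.
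$$
By (C1), $\partial Q_c+x\alpha\subset\Omega$ for $x\in Y_c$. So Lemma \ref{absorb} gives
\begin{equation}\label{apriori}
\|\widetilde A_c^{-1}\|\le C\Lambda^3\ \text{ on }Q_c,\qquad\|A_c^{-1}\|\le C\Lambda^3\ \text{ on }\partial Q_c.
\end{equation}
Let $P_c$ be the monic polynomial with the same zeros in $Q_c$, with multiplicity, as
$$\det(A_c\widetilde A_c^{-1})=\det(1+i1_{X_c}\widetilde A_c^{-1}1_{X_c}).$$
By the resolvent identity and Cramer's rule, $P_cA_c^{-1}$ is holomorphic on $Q_c$.

\begin{Lemma}\label{count}
The integer $q=\sum_c\deg P_c$ satisfies $|q-\nu(y)|<\frac14$. In particular $q\le p$. For $x\in X_c$ let $G_x=\delta_xA_c^{-1}1_{Y_c}$. Then, on $Q_c$,
\begin{equation}\label{inside}
|P_c|\,\|A_c^{-1}\|\le C\Lambda^3,\qquad|P_c|\,\|G_x\|_1\le3M,\qquad|P_c|\,\|G_x\cH-\delta_x\|_1\le\Lambda^5\epsilon_N.
\end{equation}
\end{Lemma}
\begin{proof}
Put $X_c'=B_{n_c+3N^2}$. For $z\in\partial Q_c$ and $x\in X_c'$, let $g$ be the row at the site $x$ given by Lemma \ref{neumann}. It is supported in $Y_c$, so $gA_c=g\cH$, and \eqref{apriori} gives
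\begin{equation}\label{close}
\|\delta_xA_c^{-1}-g\|\le C\Lambda^4\epsilon_N .
\end{equation}
Since $|P_c|\le1$ on $Q_c$, \eqref{inside} holds on $\partial Q_c$. The maximum principle extends it to $Q_c$.

By the argument principle,
$$
\deg P_c=\frac1{2\pi i}\int_{\partial Q_c}\tr\big((A_c^{-1}-\widetilde A_c^{-1})\cH'\big)\,dz,\qquad A_c^{-1}-\widetilde A_c^{-1}=-i\widetilde A_c^{-1}1_{X_c}A_c^{-1}.
$$
For $x\in X_c$ the row $g$ is supported in $X_c'$. So by \eqref{close}, the sites outside $X_c'$ contribute $O(\#X_c\,\Lambda^7\epsilon_N)$ to the trace. Since $\widetilde A_c^{-1}$ is holomorphic,
\begin{equation}\label{trace}
q=\sum_c\sum_{x\in X_c'}\frac1{2\pi i}\int_{\partial Q_c}W'(z+x\alpha)A_c(z)^{-1}_{xx}\,dz+O(\Lambda^8\epsilon_N).
\end{equation}

Cover $\Omega$ by discs of radius $c/M$ centered in $\Omega$, with a subordinate partition of unity satisfying $\sum|\nabla\chi_i|\le CM$. Let $g_i$ be the holomorphic rows of Lemma \ref{neumann} on these discs. At any point $z$ of a disc, the same lemma at the conjugate center gives a column $g'$ with $\|g'\|_1\le2M$ and $\|\cH(z)g'-\delta_0\|_1\le2M\epsilon_N$. Evaluating $g_i\cH g'$ in two ways shows that the entries $g_i(z)_0$ agree on overlaps up to $O(M^2\epsilon_N)$. Thus $\phi=W'\sum_i\chi_i(g_i)_0$ satisfies $|\bar\partial\phi|\le CM^3\epsilon_N$ on $\Omega$.

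By \eqref{close}, the integrand in \eqref{trace} is $\phi(z+x\alpha)+O(\Lambda^4\epsilon_N)$. On $\partial\T_y$ we have $\phi=W'\cH^{-1}_{00}+O(M^2\epsilon_N)$. Apply Stokes' theorem on the complement in $\T_y$ of the disjoint rectangles $Q_c+x\alpha$, $x\in X'_c$. It gives $q=\nu(y)+O(\Lambda^8\epsilon_N)$. Finally, $\nu(y)\le\nu(y_0)\le p+\frac12$.
\end{proof}

\noindent{\bf Step 3: Constructing the cells.}
\begin{Lemma}\label{cells}
There is an integer $b=b(d,\tau)>\tau$ with the following property. For $i=1,2$, let $\#\cB_i\le N^{d+1}$, and suppose each $z\in\T_{N^br_2}$ with $\dist(z,\cB_i)\ge r_i$ is $(N,M_i,\frac14)$-regular. Assume
$$
M_1\le M_2,\qquad r_1\le N^{-b},\qquad M_1^2r_2\le N^{-2b},\qquad\Lambda^{10}\epsilon_N\le1,\quad\text{where }\Lambda=N^bM_2 .
$$
Then there is a system of cells with $M=M_2$, $r_2\le y\le N^br_2$ and $Y_c\subset B_{N^b/2}$. Moreover, for each $z\in\cB^*:=\cB_2+B_{2N^2}\alpha$, the interval $[\Re z-r_2,\Re z+r_2]$ lies in a cell.
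\end{Lemma}
\begin{proof}
Let $m=\#\cB^*\le N^{3d+2}$ and $D=N^{d+4}$. Choose $y\in[r_2,(2m+2)r_2]$ at distance at least $r_2$ from all $|\Im z|$, $z\in\cB^*$.

We partition $\cB^*$ into classes. A class $c$ with $m_c$ points has a center $\theta_c\in\T$, and the real part of each of its points lies within $(m_c^2-1)r_2$ of $\theta_c+B_{(m_c^2-1)D}\,\alpha$. Let $I_c$ have center $\theta_c$ and radius $m_c^2r_2$. Start with singletons. Suppose that $I_c+x\alpha$ meets $I_{c'}+x'\alpha$, where $c\ne c'$, $x\in B_{m_c^2D}$, $x'\in B_{m_{c'}^2D}$ and $m_{c'}\le m_c$. Then merge the two classes and keep the center $\theta_c$. The required property persists, because $m_c^2+2m_{c'}^2\le(m_c+m_{c'})^2$.

When this process stops, all the intervals $I_c+x\alpha$, $x\in B_{m_c^2D}$, are disjoint. For equal $c$ this follows from the Diophantine condition, if $b$ is large. The same condition shows that at most $\#\cB_1$ sites $x\in B_{m_c^2D}$ have $\dist(\theta_c+x\alpha,\cB_1)<r_1$. Hence some shell $B_{n_c+6N^2}\setminus B_{n_c}$ inside $B_{m_c^2D}\setminus B_{(m_c^2-1)D}$ contains none of them. Take this shell as $Y_c\setminus X_c$.

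Now (C1) and the last assertion hold. They give $\dist(\Omega,\cB^*)\ge r_2$, which implies (C2). The sites of the shell are $(N,M_1,\frac14)$-regular at $\theta_c$, and $M_1|z-\theta_c|\le N^{-b}$ on $Q_c$. This gives (C3). Finally, (C4) holds once $b$ is so large that $\sum\#Y_c\le N^{b-1}$.
\end{proof}

In this situation let $Z'$ consist of the zeros of the $P_c$ and their conjugates, so that $\#Z'\le2p$. Use \eqref{inside} in the cells and Lemma \ref{neumann} outside them. For $\rho\le1$ we get
\begin{equation}\label{rough}
z\in\T_{r_2},\quad\dist(z,Z'+B_{N^b}\alpha)\ge\rho\quad\Longrightarrow\quad z\text{ is }(N^b,\,3M_2\rho^{-q},\,\Lambda^5\epsilon_N\rho^{-q})\text{-regular}.
\end{equation}

\medskip\noindent{\bf Step 4: Induction without loss.}
Put $a_1=2pb+2b+2$, $a_2=a_1+6p+3$, $a_0=2ba_2$ and $N'=N^{a_2}$. We claim that
\begin{equation}\label{ind}
\cP(N,K,a_0)\ \Longrightarrow\ \cP\big(N',(1+C/N)K,a_0\big).
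\end{equation}
Apply Lemma \ref{cells} with
\begin{equation}\label{choice}
\cB_1=\cB_2=Z+B_N\alpha,\qquad r_1=N^{-b},\qquad r_2=N^{-a_1},\qquad M_i=Kr_i^{-p}.
\end{equation}
The quantity $\Lambda^{10}\epsilon_N$ and all the errors below are at most $N^{a}\epsilon_N$, with $a=a(d,\tau,p)$. We fix $s$ so large that they are at most $1/N'$.

Let $(N')^{-a_0}\le\rho\le(N')^{-b}$, and let $w\in\T_{(N')^{-b}}$ satisfy $\dist(w,Z'+B_{N'}\alpha)\ge\rho$. These conditions are invariant under conjugation, so it suffices to find a row at $w$. If $\dist(w,\cB^*)\ge r_2/2$, Lemma \ref{neumann} gives one of norm at most $2K(r_2/2)^{-p}\le K\rho^{-p}$.

Otherwise $w=z+x\alpha$, where $x\in X_c$ and the disc $|\zeta-z|\le r_2/2$ lies in $Q_c$. We take the row $G_x(z)$. Its error is controlled by \eqref{inside}, and it remains to bound its norm. The disc contains at most $p$ zeros of $P_c$ and, by the Diophantine condition, at most $2p$ points of $\cB^*-x\alpha$. So for one of the radii $r=N^{-a_1-2-2i}$, $0\le i\le3p$, the annulus $r/N<|\zeta-z|<rN$ contains none of these points.

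On the circle $|\zeta-z|=r$ we have $\dist(\zeta+x\alpha,\cB^*)\ge(1-\frac1N)r$. By $\cP(N,K,a_0)$ and the last estimate of Lemma \ref{neumann}, there is a row $g$ at the site $x$, supported in $Y_c$, with $\|g\|_1\le(1+C/N)Kr^{-p}$. Since $G_x=g-(g\cH-\delta_x)A_c^{-1}1_{Y_c}$, the first estimate in \eqref{inside} yields
$$
\|G_x(\zeta)\|_1\le(1+C/N)Kr^{-p},\qquad|\zeta-z|=r.
$$
Let $z_1,\dots,z_k$ be the zeros of $P_c$ inside the circle. Then $k\le p$, $\rho\le|z-z_i|\le r/N$ and $\rho\le r$. The maximum principle for $\prod_i(\zeta-z_i)\,G_x(\zeta)$ gives
$$
\|G_x(z)\|_1\le(1+C/N)Kr^{k-p}\rho^{-k}\le(1+C/N)K\rho^{-p}.
$$
This proves \eqref{ind}.

Iterating, we obtain $\cP(N_j,K_j,a_0)$ for $N_j=N^{a_2^j}$, with $K_j\le2K$. Given $y$, choose $j$ with $N_{j+1}^{-b}<y\le N_j^{-b}$. Then $\rho=y/(10p)\ge N_j^{-a_0}$. Some $y'\in[y/2,y]$ is at distance at least $\rho$ from all $|\Im z|$, where $z$ runs over the set $Z$ of scale $N_j$. Lemma \ref{line} completes the proof of Theorem \ref{res}.\qed

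\section{Proof of the main theorems}
Under the hypotheses of Theorem \ref{res}, take $y$ to be a large multiple of $(K\eta)^{1/p}$. Lemma \ref{ids} then gives, for all small $\eta$,
\begin{equation}\label{holder}
\cN(E+\eta)-\cN(E-\eta)\le C(K\eta)^{1/p}.
\end{equation}

\subsection{Proof of Theorem \ref{main}}
Divide the operator by $\lambda$, so that the hopping is $\lambda^{-1}\widehat V$, and let $p=2m_0$. Given $E_0\in\R$, choose $y_0\le h/2$ such that all zeros of $W-E_0$ in $\T_{y_0}$ are real. For $E$ near $E_0$, let $Z$ be the set of zeros of $W-E$ in $\T_{y_0}$. By Rouch\'e's theorem there are at most $p$ of them, with multiplicity, and they stay away from $\partial\T_{y_0}$. Hence $|W(z)-E|\ge K^{-1}\min\{1,\dist(z,Z)\}^p$ on $\T_{y_0}$, with $K\ge1$ independent of $E$.

On $\partial\T_{y_0}$ we have $\cH^{-1}=\diag(W(z+n\alpha)-E)^{-1}+O(\lambda^{-1})$. So \eqref{H} holds for large $\lambda$ by the argument principle, with $C_*$ independent of $\lambda$. Fix a large $N\ge K$. The row $(W(z)-E)^{-1}\delta_0$ has error $O(\lambda^{-1}K\rho^{-p})$ when $\dist(z,Z)\ge\rho$. Thus $\cP(N,K,a_0)$ holds for large $\lambda$, and \eqref{holder} holds uniformly near $E_0$. The rescaled spectra lie in a fixed compact interval, which is covered by finitely many such neighborhoods.\qed

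\subsection{Proof of Theorem \ref{you}}
From now on the operator is \eqref{schr}, so $\epsilon_N=2^{-N}$. Fix a potential $W_0$ and a spectral energy $E_0$ with Lyapunov exponent $L_0>0$, and let $p=2\omega(E_0)$. Constants may now depend on $(W_0,E_0)$. Choose $y_0<h/2$ with $L(E_0,\cdot)$ affine on $[0,2y_0]$. By (F1), (F3) and \eqref{acc}, on a neighborhood $\cU$ of $(W_0,E_0)$ in $C_h^\omega\times\R$ we have $L>0$, and \eqref{H} holds with $\nu(y_0)=p$.

\begin{Lemma}\label{start}
If $\cU$ is small enough, then for every $a$ and all $N\ge N_1(a)$, $\cP(N,N,a)$ holds throughout $\cU$.
\end{Lemma}
\begin{proof}
The function $\frac1n\ln\|S_n\|$ is subharmonic and uniformly bounded on $\T_{h/2}$. Consider harmonic measure in $0<\pm\Im z<h/2$, seen from a point of height $\pm20n^{-\sigma}$. The line of height $\pm h/2$ and the exceptional set in (F2) have measure $O(n^{-\sigma})$. Together with the maximum principle this gives
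\begin{equation}\label{upper}
\ln\|S_n(z)\|\le nL_n(E)+Cn^{1-\sigma},\qquad z\in\T_{20n^{-\sigma}}.
\end{equation}
Let $\e=\min\{1,L_0\}/10$. Use \eqref{upper} at one large scale, submultiplicativity and (F1). After shrinking $\cU$, we get $L\ge L_0-\e$, and $\|S_m(z)\|\le Ce^{m(L_0+\e)}$ for all $m\ge0$ and all $z$ in a fixed strip.

Cover $\T_{n^{-\sigma}}$ by $Cn^\sigma$ discs of radius $2n^{-\sigma}$, with real centers $\theta$ such that $S_{2n}(\theta-n\alpha)$ satisfies the estimate in (F2). For each disc, let $f(z)$ be the entry of $S_{2n}(z-n\alpha)$ that is largest at the center. Up to sign, $f$ is the determinant of the restriction $\cH_I(z)$ to an interval $I\subset B_n$ with endpoints within $2$ of $\pm n$. By \eqref{upper}, $|f(z)|\le e^{Cn^{1-\sigma}}|f(\theta)|$ for $|z-\theta|\le8n^{-\sigma}$. By Jensen's formula, $f$ has at most $Cn^{1-\sigma}$ zeros in $|z-\theta|\le4n^{-\sigma}$. Divide them out and apply Harnack's inequality. At points of the original disc at distance at least $e^{-n^{\sigma/2}}$ from the zeros, we get
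$$
\ln|f(z)|\ge\ln|f(\theta)|-Cn^{1-\sigma/2}\ge2n(L_0-2\e).
$$
At such points, Cramer's rule shows that $g=\delta_0\cH_I^{-1}$ satisfies $|g(x)|\le Ce^{6\e n-|x|L_0}$. So there is a set of at most $Cn$ points such that every $z\in\T_{n^{-\sigma}}$ at distance at least $e^{-n^{\sigma/2}}$ from it is $(n,e^n,\frac14)$-regular.

Given $N$, put $\widetilde N=\lceil(\ln N)^{3/2}\rceil$, $n_2=\lceil\widetilde N^{1/2}\rceil$ and $n_1=\lceil n_2^{\sigma/4}\rceil$. Lemma \ref{cells} applies at the scale $\widetilde N$, with $M_i=e^{n_i}$ and $r_i=\exp(-n_i^{\sigma/2})$. For large $N$ we have $\widetilde N^b\le N$, $3M_2\le N$, $N^{-b}\le r_2$ and $\Lambda^52^{-\widetilde N}N^{ap}\le1/N$. So \eqref{rough} gives $\cP(N,N,a)$.
\end{proof}

Hence \eqref{holder} holds uniformly on $\cU$, which proves Theorem \ref{you} for $\cN$. The estimate for $L$ follows from the Thouless formula $L(E)=\int\ln|E-E'|\,d\cN(E')$, since the Hilbert transform preserves local H\"older continuity of any order in $(0,1)$.\qed

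\subsection{Reduction to the resonant sites}
We turn to Theorem \ref{sharp}, and keep $E=E_0$ fixed. Say that $W$ satisfies $({\rm A}_t)$ if $(W,E)\in\cU$ and $\partial_yL(E,y)=\pi p$ for $e^{-t}\le y\le y_0$. The potential $W_0$ satisfies $({\rm A}_t)$ for all $t$. Under $({\rm A}_t)$ all these heights are invertible. So Theorem \ref{res} and the maximum principle give
\begin{equation}\label{allheights}
\|\cH(z)^{-1}\|\le C|\Im z|^{-p},\qquad2e^{-t}\le|\Im z|\le y_0 .
\end{equation}
Write $\cH(z,w)$ for the operator with potential $W+w$, where $w$ may be complex. It is a symmetric matrix. Put $\chi=6\tau+4$. Below, $o(1)$ refers to $t\to\infty$ and is uniform in $W$.

\begin{Lemma}\label{renorm}
There is $\gamma\in(0,1)$ such that, if $t$ is large and $W$ satisfies $({\rm A}_t)$, the following objects exist: an integer $R\ge t^\gamma$, phases $\theta_1,\dots,\theta_r\in\T$, positive integers $k_j$ with $\sum k_j=p$, and functions $\varphi_j(z,w)$, holomorphic and bounded by $e^R$ for $|z-\theta_j|,|w|_h\le e^{-R}$. With
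$$\delta=e^{-R^2},\qquad\delta'=e^{-R^3},\qquad\mu=e^{-R^{\chi+4}},\qquad\ell_0=R^{\chi+7},$$
they have these properties.
\begin{enumerate}
\item[(a)] $\|\theta_j-\theta_{j'}+x\alpha\|_{\R/\Z}\ge\frac12e^{-R}$ for $|x|\le\ell_0$, unless $j=j'$ and $x=0$.
\item[(b)] $D_w\varphi_j(z,0)w=\sum_x\psi_j(z)_x^2\,w(z+x\alpha)$, where $\psi_j(z)\in\ell^2$ is holomorphic, $\psi_j(z)_0=1$, $\|\psi_j\|\le e^R$ and $\|1_{|x|>R^3}\psi_j\|\le\delta$.
\item[(c)] Given $\theta\in\T$, let $\cR$ be the set of sites $x$ with $\|\theta+x\alpha-\theta_j\|_{\R/\Z}<\delta$ for some $j=j(x)$. For $|z-\theta|,|w|_h\le\delta'$, the restriction of $\cH(z,w)$ to $\Z\setminus\cR$ is invertible. The Schur complement $\cJ(z,w)$, a tridiagonal matrix on $\cR$, is within $\mu$ in norm of $\diag\big(\varphi_{j(x)}(z+x\alpha,w)\big)$.
\item[(d)] The Taylor coefficients of $\varphi_j(\cdot,0)$ at $\theta_j$ of order less than $k_j$ are at most $\mu$ in modulus. The one of order $k_j$ is $s_j(1+o(1))$, with $s_j$ real and $e^{-CR}\le|s_j|\le e^{CR}$.
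\item[(e)] $\sum_{k_j\ \rm odd}\sgn s_j=0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
{\bf Step 1. Widely separated cells.}
Put $a_3=4(\chi+7)^{p^2+1}$, $m_1=4p^2+2$ and $\gamma=\frac12a_3^{-m_1}$. Let $N=\lceil t^\gamma\rceil$, $D_m=N^{a_3^m}$ and $\rho_0=D_{m_1}^{-b}$. Then $D_{m_1}\le t$. Take the set $Z$ of $\cP(N,N,a)$, where $N^{-a}=\rho_0^{5p}$.

For $z,z'\in Z$ there is at most one $x$ with $|x|\le D_{m_1}$ and $\|\Re(z-z')+x\alpha\|_{\R/\Z}\le\rho_0$. Call it a resonance, and call this distance its size. There are at most $4p^2$ resonances. So we can choose consecutive scales $D=D_m$ and $D'=D_{m+1}$, $1\le m<m_1$, such that no resonance has $D<|x|\le D'$. Next choose $y\in[c\rho_0^{4p},\rho_0^{4p}]$ such that no size, and no $|\Im z|$ with $z\in Z$, lies in $[y/2,3y]$.

Having a resonance with $|x|\le D$ and size less than $y/2$ is now an equivalence relation on $Z$. For each class $c$, let $I_c$ be the interval of radius $y$ about the real part of a representative. Put $X_c=B_{2D}$ and $Y_c=B_{D'/2}$. The choice of $D$ and $y$ gives (C1). The set $\Omega$ is at distance at least $y/2$ from $Z+B_{3N^2}\alpha$, which gives (C2) with $M=N(y/2)^{-p}$. For $x\in Y_c\setminus X_c$, the rectangle $Q_c+x\alpha$ is at distance at least $\rho_0/2$ from $Z+B_N\alpha$. This gives (C3), with $M_1=N(\rho_0/2)^{-p}$ and with error $1/N$. Condition (C4) holds with $\Lambda=N^C$.

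Since $y\ge e^{-t}$, we have $\nu(y)=p$. By Lemma \ref{count}, the $P_c$ have exactly $p$ zeros in total. By \eqref{apriori}, these are at distance at least $c\Lambda^{-3}$ from $\partial Q_c$.

Among the numbers $D^{2(\chi+5)^i}$, $0\le i\le p^2$, choose $R$ such that no distance between two zeros of the same $P_c$ lies in $[e^{-R^{\chi+5}},e^{-R})$. Note that $D^2\le R$ and $\ell_0^2\le D'\le t$. The zeros of each $P_c$ fall into groups of diameter less than $e^{-R^{\chi+5}}$, at mutual distance at least $e^{-R}$. Number all the groups by $j$. Let $k_j$ be the size of a group, with multiplicity, and $z_j$ one of its points.

We record a cutoff estimate. Let $z\in Q_c$, $|w|_h\le e^{-R}$ and $R\le n\le\ell_0$. Suppose $\cH(z,w)u=0$ on $n\le|x|\le4n$. The rows in (C3) give $|u(x)|\le\frac12\max_{|x'-x|\le N+1}|u(x')|$ for $n+N\le|x|\le4n-N$. Iterating, and using $N+1\le R^{1/4}$, we get
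\begin{equation}\label{cut}
\|\cH1_{B_{2n}}u-1_{B_{2n}}\cH u\|\le e^{-n/\sqrt R}\|u\|.
\end{equation}
This remains true if the origin is moved to any site of $X_c$.

\smallskip\noindent{\bf Step 2. Deleting one site.}
Let $A_c(z_j)\psi=0$, $\psi\ne0$. Then $\psi=-i\widetilde A_c^{-1}1_{X_c}\psi$. Normalize so that $\psi(x_j^*)=1=\max_{X_c}|\psi|$, with $x_j^*\in X_c$. Then $\|\psi\|\le C\Lambda^4$. Comparing \eqref{cut} for $n=\ell_0$ with \eqref{allheights}, we find
$$|\Im z_j|\le e^{-R^{\chi+5}}.$$
Set $\theta_j=\Re z_j+x_j^*\alpha$. The points $\theta_j+x\alpha$, $|x|\le\ell_0$, lie at depth at least $c\Lambda^{-3}$ inside the disjoint intervals of (C1). Two of them in the same interval come from different groups. This proves (a).

Move the origin to $x_j^*$ and shift the phase accordingly. Let $A^\circ$ be $A_c$ with the site $0$ deleted. At the zero $z_j$, suppose $A^\circ u=f$, and put $u(0)=0$. By symmetry, $\sum_{\pm x\ge1}\psi(x)f(x)=-u(\pm1)$. Solving the recurrence outwards from $0$ then gives $\|1_{X_c}u\|\le e^{CD}\|f\|$. Since
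$$\widetilde A_cu=f+(u(1)+u(-1))\delta_0-i1_{X_c}u,$$
we get $\|u\|\le e^{CD}\|f\|$. Being symmetric, $A^\circ$ is invertible. As $R\ge D^2$, the bound $\|(A^\circ)^{-1}\|\le e^{R/2}$ holds for $|z-\theta_j|,|w|_h\le e^{-R}$.

Define $\psi_j=\delta_0-(A^\circ)^{-1}(\delta_1+\delta_{-1})$, and define $\varphi_j$ by $A_c\psi_j=\varphi_j\delta_0$. Differentiating $\varphi_j=\psi_j^TA_c\psi_j$ gives the formula in (b). The tail bound follows from \eqref{cut} with $2n=R^3$ and the bound on $(A^\circ)^{-1}$.

\smallskip\noindent{\bf Step 3. The Schur complement.}
By (a), the sites of $\cR$ are more than $\ell_0$ apart. Let $\cH^\circ$ be the restriction of $\cH(\theta)$ to $\Z\setminus\cR$. For each $x\notin\cR$ we exhibit a row for $\cH^\circ$, of norm at most $e^{CR^2}$ and error at most $\frac14$.

If $\dist(x,\cR)\le3R^3$, take the corresponding row of $(A^\circ)^{-1}$, cut off by \eqref{cut} with $n=4R^3$. Now let $\dist(x,\cR)>3R^3$. If $\theta+x\alpha\in\Omega$, use (C2). Otherwise $\theta+x\alpha=\vartheta+x'\alpha$, with $\vartheta\in I_c$ and $x'\in X_c$. The sites $x-x'+x_j^*$ are not in $\cR$, so $|P_c(\vartheta)|\ge(\delta/2)^p$. Take the row $\delta_{x'}A_c(\vartheta)^{-1}$, bounded by \eqref{inside} and cut off with $n=R^3$.

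As in Lemma \ref{line}, $\|(\cH^\circ)^{-1}\|\le e^{CR^2}$. This persists for $|z-\theta|,|w|_h\le\delta'$. For $x\in\cR$, translate $\psi_{j(x)}$ to $x$ and cut it off with $2n=\ell_0$. The resulting vector equals $\delta_x$ on $\cR$, and $\cH$ maps it to $\varphi_{j(x)}\delta_x+O(e^{-R^{\chi+6}})$. Hence $\cJ\delta_x=\varphi_{j(x)}\delta_x+O(e^{CR^2-R^{\chi+6}})$, which proves (c).

\smallskip\noindent{\bf Step 4. Taylor coefficients and signs.}
Since $A^\circ$ is invertible, $\varphi_j(\cdot,0)=1/(A_c^{-1})_{00}$ has the same zeros as the translate of $P_c$ on $|z-\theta_j|\le e^{-R}$. Divide it by the monic polynomial of the $j$-th group. The quotient is at most $e^{CR}$ by the maximum principle. By \eqref{inside}, its modulus at $\theta_j$ is at least $e^{-CR}$. The $k_j$ zeros are within $2e^{-R^{\chi+5}}$ of $\theta_j$, so (d) follows with a complex $s_j$.

Cauchy's estimates now give, for $|\theta'-\theta_j|,|w|_h\le\delta$ and $|\xi|\le3\delta$,
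\begin{equation}\label{taylor}
\varphi_j(\theta'+\xi,w)=\sum_{i<k_j}\frac{\partial_z^i\varphi_j(\theta',w)}{i!}\xi^i+s_j\xi^{k_j}(1+o(1)).
\end{equation}
By (c), $\varphi_j(\theta_j+\delta/2,0)$ is within $\mu$ of a real number. So we may replace $s_j$ by its real part.

For (e), fix $\theta$ and $\cR$, and let $0\le\eta\le\delta'$. Restrict $\cH(\theta+\eta)$ to a long open interval with endpoints in $\cR$. Its number of negative eigenvalues is the sum of those of its restriction to $\Z\setminus\cR$ and of the Schur complement. The first summand is independent of $\eta$, by invertibility. The total, per unit length, tends to $\cN(E)$ for every phase. Hence the number of negative eigenvalues of $\cJ(\theta+\eta,0)$ per unit length is asymptotically independent of $\eta$.

On the other hand, for $(\delta')^2\le|\xi|\le3\delta$, the number $\Re\varphi_j(\theta_j+\xi,0)$ has the sign of $s_j\xi^{k_j}$ and modulus greater than $2\mu$. By (c) and equidistribution, the same density is
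$$
\sum_j\big|\{\xi\in(\eta-\delta,\eta+\delta):s_j\xi^{k_j}<0\}\big|+O((\delta')^2)={\rm const}-\eta\sum_{k_j\ \rm odd}\sgn s_j+O((\delta')^2).
$$
Comparing $\eta=0$ and $\eta=\delta'$ proves (e).
\end{proof}

\subsection{Fusing the resonances}
\begin{Proposition}\label{fuse}
Let $t$ be large and let $W$ satisfy $({\rm A}_t)$. There are a real trigonometric polynomial $w$ with $|w|_h\le e^{-t^\gamma}$, a number $\ell\ge e^{t^\gamma}$ and a phase $\theta\in\T$ with the following property. For every $\zeta\in\C$ with $e^{-\ell^{1/3}}\le|\zeta|\le e^{-\ell^{\gamma/5}}$, some unit vector $\psi$ supported in $[-2\ell,2\ell]$ satisfies
\begin{equation}\label{quasi}
\|\cH(\theta+\zeta,w)\psi\|\le|\zeta|^{p-o(1)}.
\end{equation}
\end{Proposition}
\begin{proof}
Apply Lemma \ref{renorm}. By (e), we can order the groups so that those with even $k_j$ come first, and the signs of $s_j$ alternate among the rest. Put
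$$
\ell_1=\lceil e^{R^{\chi+1}}\rceil,\qquad\ell_{j+1}=\ell_j^3,\qquad\ell=e^{R^{\chi+2}},\qquad\delta''=e^{-R^{\chi+3}}.
$$
Take $\theta=\theta_1$ in (c). By Dirichlet's theorem and the Diophantine condition, any $n$ consecutive points of an orbit are $Cn^{-1/\tau}$-dense. So the gaps of $\cR$ are at most $e^{CR^2}$. For the same reason we can choose $0=x_1<\dots<x_r$ in $\cR$ with
$$
\ell_j\le x_{j+1}-x_j\le2\ell_j,\qquad\|\theta_j'-\theta_j\|_{\R/\Z}\le C\ell_1^{-1/\tau},\quad\text{where }\theta_j'=\theta+x_j\alpha .
$$
Choose also $x_0\in\cR\cap[-2\ell,-\ell]$ and $x_{r+1}\in\cR\cap[\ell,2\ell]$. The \emph{jet} $[f]$ of a function $f(\zeta)$ is its Taylor polynomial of degree $p-1$ at $0$. We measure jets by their largest coefficient.

\smallskip\noindent{\bf Step 1. Prescribing the jets.}
Let $\Phi(w)=\big([\cJ_{x_jx_j}(\theta+\zeta,w)]\big)_{1\le j\le r}$. It is real for real $w$. By (a), the points $\theta'_{j'}+x\alpha$, $|x|\le R^3$, are $\frac14e^{-R}$-separated. At most $p$ of them lie within $cR^{-3\tau}$ of a given $\theta_j'$; call these near. For $0\le i<p$ let
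$$
w_{j,i}(z)=P\big(\sin2\pi(z-\theta_j')\big)\cos^{2m}\pi(z-\theta_j'),\qquad m=R^{6\tau+3}.
$$
Here the real polynomial $P$, of degree less than $p^2$, is chosen by Hermite interpolation so that $w_{j,i}$ has jet $\zeta^i$ at $\theta_j'$ and jet $0$ at the other near points. Its coefficients are at most $e^{CR}$. So $|w_{j,i}|\le e^{CR}$ on $\T_{e^{-R}}$, the jets at the remaining points are at most $e^{-cR^3}$, and $|w_{j,i}|_h\le e^{R^\chi}$.

Regard $\Phi$ as a function of the coefficients of $w$ in this basis. On the polydisc of radius $e^{-2R^\chi}$ it is holomorphic and bounded by $e^{CR^3}$. By (b) and (c), $D\Phi(0)=1+o(1)$. Hence $\Phi$ has a continuous real inverse on the ball of radius $e^{-6R^\chi}$ about $\Phi(0)$, with values in $|w|_h\le e^{-R^\chi}$.

Let $f_j$ be $\Phi_j(0)$ with its terms of degree less than $k_j$ removed. By (c) and (d), the removed terms are at most $e^{CR}\ell_1^{-1/\tau}$. If $r\ge2$, then $f_j=s_j(1+o(1))\zeta^{k_j}+\cdots$, with coefficients at most $e^{CR}$. Thus $w(v)=\Phi^{-1}(f+v)$ is defined for all real $r$-tuples of jets with $|v|\le\delta''$.

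\smallskip\noindent{\bf Step 2. A finite tridiagonal matrix.}
Let $w=w(v)$ and $|\zeta|\le\delta''$. Let $x\in\cR\cap(x_0,x_{r+1})$ be different from $x_1,\dots,x_r$, and put $j=j(x)$. Then $\theta+\zeta+x\alpha=\theta'_j+\xi$, where $\ell^{-C}\le|\xi|\le3\delta$ by the Diophantine condition. The sum in \eqref{taylor} at $\theta_j'$ is $O(\delta'')$, so $|\cJ_{xx}|\ge\ell^{-C}$. The off-diagonal entries of $\cJ$ are at most $\mu$, which is much smaller. We can therefore eliminate all these sites by a second Schur complement.

What remains is a tridiagonal matrix $\Gamma(\zeta)$ on $x_1,\dots,x_r$, with $|\Gamma_{jj}-\cJ_{x_jx_j}|\le\mu$. Let $t_j$ be the resulting coupling between $x_j$ and $x_{j+1}$, for $0\le j\le r$. In the Neumann series for $t_j$, each step along $\cR$ costs a factor $\mu\ell^C$, and at least $(x_{j+1}-x_j)e^{-CR^2}$ steps are needed. On the other hand, Cramer's rule gives $t_j=\pm1/\det\cH_{(x_j,x_{j+1})}$. Therefore
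\begin{equation}\label{tunnel}
|t_0|,|t_r|\le e^{-\sqrt\ell},\qquad e^{-C\ell_j}\le|t_j|\le e^{-\sqrt{\ell_j}}\quad(1\le j<r).
\end{equation}
Put $T_j=[t_j^2]$ for $1\le j<r$. Then $T_j(0)>0$. The harmonic function $\ln|t_j|$ is $O(\ell_j)$ on $|\zeta|\le\delta''$, so the coefficients of $T_j/T_j(0)$ are at most $(\delta'')^{-2p}$.

\smallskip\noindent{\bf Step 3. A zero of order $p$.}
If $r\ge2$, let $\pi_j(T)$ be given by Lemma \ref{model}. If $r=1$, then $f_1=0$ and we put $\pi_1=0$. The continuous map
$$
v\longmapsto\big(\pi_j(T(v))-[\Gamma_{jj}-\cJ_{x_jx_j}]\big)_j
$$
sends the cube $|v|\le\delta''$ into itself, since $e^{-\ell_1^{2/5}}+\mu(\delta'')^{-p}\le\delta''$. Take a Brouwer fixed point. There $[\Gamma_{jj}]=f_j+\pi_j$, so $\det\Gamma$ vanishes to order $p$ at $0$. By the Schwarz lemma, $|\det\Gamma(\zeta)|\le e^{CR}(|\zeta|/\delta'')^p$.

The corner entry of $\Gamma^{-1}$ is $\pm t_1\cdots t_{r-1}/\det\Gamma$. By \eqref{tunnel}, some unit vector $\phi$ has $\|\Gamma(\zeta)\phi\|\le e^{C\ell_r}|\zeta|^p$. Extend $\phi$ to a vector $\psi$ that vanishes outside $(x_0,x_{r+1})$ and solves the equation between the $x_j$. Then $\|\psi\|\ge1$ and
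$$
\cH\psi=\Gamma\phi+t_0\phi_1\delta_{x_0}+t_r\phi_r\delta_{x_{r+1}} .
$$
Since $\ell_r=\ell^{o(1)}$, this gives \eqref{quasi} in the stated range.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
Let $W,w,\ell$ be as in Proposition \ref{fuse}, with $(W+w,E)\in\cU$.

\noindent{\bf Step 1. A lower bound for the IDS.}
Put $\rho=e^{-\ell^{\gamma/5}}$. For real $\zeta\in[\rho/2,\rho]$, \eqref{quasi} gives $\|\cH\psi\|\le\eta/2$, with $\eta=\rho^{p-o(1)}$. So the spectral projection $\Pi$ of $\cH$ onto $[-\eta,\eta]$ satisfies $\sum_{|x|\le2\ell}\Pi_{xx}\ge\langle\psi,\Pi\psi\rangle\ge\frac34$. Integrating over the phase, we obtain for the potential $W+w$
\begin{equation}\label{lower}
\cN(E+\eta)-\cN(E-\eta)\ge\frac{3\rho}{8(4\ell+1)}=\eta^{\frac1p+o(1)} .
\end{equation}

\noindent{\bf Step 2. The potential $W+w$ satisfies $({\rm A}_{\ell^{1/4}})$.}
Let $N=\lceil e^{\ell^{1/4}}\rceil$. By Lemma \ref{start}, we can apply Lemma \ref{cells} to $W+w$ with the choice \eqref{choice}. It gives an invertible height $y\le N^{-b}$, and $\nu(y)=q\le p$ by Lemma \ref{count} and \eqref{acc}. By \eqref{rough} and Lemma \ref{line}, there is a height $y'\in[e^{-\ell^{1/3}},2e^{-\ell^{1/3}}]$ at which
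$$\|\cH^{-1}\|\le N^C(y')^{-q}=(y')^{-q-o(1)}.$$
Then \eqref{quasi} with $\zeta=iy'$ forces $q=p$. So $L(E,\cdot)$ has slope $\pi p$ at both $y$ and $y_0$, and the claim follows by convexity.

\noindent{\bf Step 3. Iteration.}
Start from $W_0$ and a large $t_0$. Given $W_n$ satisfying $({\rm A}_{t_n})$, let $w_n,\ell^{(n)},\eta_n$ be as above. Put $W_{n+1}=W_n+w_n$ and $t_{n+1}=(\ell^{(n)})^{1/4}\ge\exp(t_n^\gamma/4)$. The $W_n$ converge to a potential $W$, and they all lie within $2e^{-t_0^\gamma}$ of $W_0$. In particular we never leave $\cU$. Moreover
$$
|W-W_{n+1}|_h\le2\exp\big(-(\ell^{(n)})^{\gamma/4}\big)\le\eta_n .
$$
By \eqref{lower} and the min-max principle, the IDS of $W$ satisfies $\cN(E+2\eta_n)-\cN(E-2\eta_n)\ge\eta_n^{1/p+o(1)}$. Together with \eqref{holder}, this shows that the lower limit in (1) is $\frac1p$. We have $L(E)>0$ and $2\omega(E)\le p$ on $\cU$, and Theorem \ref{you} excludes $2\omega(E)<p$. This proves (1).

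\noindent{\bf Step 4. Generic potentials.}
For an interval $I$ with rational endpoints, a rational $\beta>0$ and an integer $n$, consider the set
$$
\{W\in C_h^\omega:\ |\cN(E)-\cN(E')|\le n|E-E'|^\beta\text{ for all }E,E'\in I\}.
$$
It is closed, so its boundary is closed and nowhere dense. Remove these countably many boundaries from $C_h^\omega$; a dense $G_\delta$ set remains. Suppose that $W$ belongs to it, and that its IDS is $\beta$-H\"older near a spectral energy $E$ with $L(E)>0$, for a rational $\beta>\frac1{2\omega(E)}$. Then $W$ is an interior point of one of the sets above, with $I$ a neighborhood of $E$. This contradicts (1). The converse is Theorem \ref{you}.\qed

\section{Appendix}
It remains to prove the algebraic lemma used in Proposition \ref{fuse}. We work in the ring of jets $\R[\zeta]/(\zeta^p)$.

\begin{Lemma}\label{model}
Let $r\ge2$, $k_1+\dots+k_r=p$, $\ell_{j+1}=\ell_j^3$ and $M_j=\exp(\ell_j^{2/5})$, with $\ell_1$ large in terms of $p$ and a constant $C_1$. Let $f_j=s_j\zeta^{k_j}+\cdots$ be jets with $|f_j|\le M_1$ and $|s_j|\ge M_1^{-1}$. Assume that the even $k_j$ come first, and that the signs of $s_j$ alternate among the rest. Consider all tuples of jets $T=(T_1,\dots,T_{r-1})$ with
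$$
e^{-C_1\ell_j}\le T_j(0)\le e^{-\sqrt{\ell_j}},\qquad|T_j/T_j(0)|\le M_1 .
$$
There are jets $\pi_j$, continuous in $T$ and with $|\pi_j|\le M_1^{-1}$, such that the following holds. Every symmetric tridiagonal matrix $\Gamma(\zeta)$ with $[\Gamma_{jj}]=f_j+\pi_j$ and $[\Gamma_{j,j+1}^2]=T_j$ has $[\det\Gamma]=0$.
\end{Lemma}
\begin{proof}
The determinant is the product of the pivots
$$F_1=f_1+\pi_1,\qquad F_{j+1}=f_{j+1}+\pi_{j+1}-T_j/F_j,$$
provided $F_1,\dots,F_{r-1}$ are units. We choose the $\pi_j$ in stages. At the start of stage $j<r$, the earlier pivots are units, and
$$
F_j=a\zeta^n+\cdots,\qquad n=k_1+\dots+k_j,\qquad|F_j|\le M_j,\qquad|a|\ge M_j^{-1}.
$$
The sign of $a$ does not depend on $T$, and it equals $\sgn s_j$ when $n$ is odd. All this holds for $j=1$ with $\pi_1=0$.

Write $k=k_{j+1}$, $s=s_{j+1}$ and $\varsigma=\sgn(as)$. There is a factorization $\xi^{n+k}+\varsigma=P(\xi)Q(\xi)$ into coprime real monic polynomials of degrees $n$ and $k$. Indeed, if $n$ is even, take for $P$ a product of real quadratic factors. If in addition $k$ is odd, then $P$ has no real root, so $P(0)=1$. If $n$ is odd, then $k$ is odd and $\varsigma=-1$ by the ordering, and we give one of the roots $\pm1$ to each factor. In all cases $|P(0)|=1$.

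Define $\varrho>0$ by $\varrho^{n+k}=T_j(0)/|as|$. Then $e^{-C\ell_j}\le\varrho\le M_j^{-4}$. The rescaled jets
$$
\widehat F=\frac{F_j(\varrho\xi)}{a\varrho^n},\qquad\widehat f=\frac{f_{j+1}(\varrho\xi)}{s\varrho^k},\qquad\widehat T=\frac{T_j(\varrho\xi)}{as\varrho^{n+k}}
$$
are within $M_j^{-2}$ of $\xi^n$, $\xi^k$ and $\varsigma$ respectively. We solve
$$
(\widehat F+U)(\widehat f+U')\equiv\widehat T\pmod{\xi^{n+k}},\qquad\deg U<n,\quad\deg U'<k.
$$
For the limiting data, $(P-\xi^n,Q-\xi^k)$ is a solution. The linearization there is $(\dot U,\dot U')\mapsto\dot UQ+P\dot U'$, which is invertible because $P$ and $Q$ are coprime. The implicit function theorem gives a nearby solution, continuous in the data.

Add $a\varrho^nU(\zeta/\varrho)$ to $\pi_j$, and set $\pi_{j+1}=s\varrho^kU'(\zeta/\varrho)$. Both corrections are at most $M_j^{-2}$. The earlier pivots do not change, and $F_j$ becomes a unit. The next pivot vanishes to order $n+k$, and
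$$
F_{j+1}(\varrho\xi)=s\varrho^k\Big(\frac{\xi^{n+k}}{P(\xi)}+O(M_j^{-2})\Big).
$$
If $j+1=r$, then $n+k=p$ and $F_r=0$, as required. Otherwise the leading coefficient of $F_{j+1}$ is $s\varrho^{-n}(P(0)^{-1}+O(M_j^{-2}))$, and $|F_{j+1}|\le e^{C\ell_j}\le M_{j+1}$. So the hypotheses of the next stage hold. Each $\pi_j$ is a sum of at most two corrections, whence $|\pi_j|\le M_1^{-1}$.
\end{proof}

\end{document}
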